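\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\X}{\mathcal{X}}
\DeclareMathOperator{\Or}{Or}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\vol}{vol}

\title[Simplicial volumes of open manifolds]{On the simplicial volumes of
open surface bundles and of locally symmetric spaces of rank two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a product of two open hyperbolic surfaces of finite area has
positive simplicial volume, equal to six times its Euler characteristic.
Positivity also holds for the corresponding surface bundles, and for all
finite-volume locally symmetric spaces of non-compact type and rank two.
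\end{abstract}

\maketitle

Gromov~\cite{gromov} defined the simplicial volume $\|M\|\in[0,\infty]$ of a
connected oriented manifold without boundary, compact or not, as the infimum
of the $\ell^1$-norms of its locally finite real fundamental cycles. It is
multiplicative in finite coverings. If at least one of $F$ and $B$ is closed,
then the product $X=F\times B$ satisfies
\begin{equation}\label{lower}
\|X\|\geq\|F\|\cdot\|B\| \ .
\end{equation}
Hoster and Kotschick~\cite{HK} extended this to closed surface bundles
$\pi\colon X\to B$. They evaluated on $[X]$ the bounded class
$e\cup\pi^*\omega_B$, where $e$ is the vertical Euler class and $\omega_B$ is
dual to $[B]$. For open manifolds the picture is quite different:

\begin{ex}\label{e:three}
A punctured torus $S$ has $\|S\|=2$, but $\|S\times S\times S\|=0$. In fact,
the simplicial volume vanishes for every product of three tame open
manifolds~\cite{gromov,FM}. It also vanishes for arithmetic locally symmetric
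spaces of $\Q$-rank at least $3$, by L\"oh and Sauer~\cite{LoS}, and for the
moduli spaces $\mathcal M_{g,n}$ of complex dimension at least $3$, by
Ji~\cite{Ji}.
\end{ex}

On the other side, positivity is known for closed locally symmetric spaces of
non-compact type~\cite{LaS,B07} and for several families of $\Q$-rank
one~\cite{hilbert,KK,BKK}. These results leave open the borderline cases:
products of two open manifolds, spaces of $\Q$-rank two, and the moduli spaces
$\mathcal M_{0,5}$ and $\mathcal M_{1,2}$. To our knowledge it has not been
decided even whether $\|S\times S\|$ is zero. We show that $\|S\times S\|=6$,
and settle the two moduli spaces. We also prove positivity in $\Q$-rank one,
and in $\Q$-rank two under a hypothesis which always holds in real rank two
(Theorem~\ref{t:sym}).

Say that a manifold $M$ of dimension at least $2$ has \emph{amenable ends} if
it is the interior of a compact connected oriented smooth manifold $\bar M$
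whose boundary components, if any, have amenable fundamental groups. By Kim
and Kuessner~\cite{KiKu}, $\|M\|$ then equals the relative simplicial volume
$\|\bar M,\partial\bar M\|$.

\begin{thm}\label{t:main}
Let $B$ have amenable ends. Then~\eqref{lower} holds in each of the following
cases:
\begin{enumerate}
\item[(a)] $X=F\times B$, where $F$ has amenable ends;
\item[(b)] $X$ is the interior of an oriented bundle over $\bar B$ whose fiber
$\bar F$ is a compact connected oriented surface with non-empty boundary.
\end{enumerate}
\end{thm}

We use the class of Hoster and Kotschick. It vanishes on the horizontal part
of the boundary because $e$ does, and on the vertical part because $\omega_B$
does. As bounded cohomology has no excision, this does not make it a relative
bounded class, and by Example~\ref{e:three} such reasoning must fail when the
boundary has three parts. With only two parts, the boundary is a tree of
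spaces. We shall see that on it the class is a pointwise limit of bounded
coboundaries, which is enough for evaluating it on $\ell^1$-chains.

By a \emph{cochain on a $G$-set} $S$ we mean a bounded, $G$-invariant,
alternating real function on some $S^{k+1}$. If $G=\pi_1(N)$ and
$f\colon\tilde N\to S$ is an equivariant map of sets, not necessarily
continuous, then evaluation at the vertices turns a cochain $\beta$ on $S$
into a bounded singular cochain $f^*\beta$ on $N$. If the stabilizers of $S$
are amenable, then these cochains compute $H^*_b(G)$ isometrically, and $f^*$
induces the canonical isometry $H_b^*(G)\cong H^*_b(N)$. For this and other
standard facts on bounded cohomology see~\cite{frigerio}.

The following proposition is the main step. Its proof uses a variant of the
aligned chains of Bucher and Monod~\cite{BM}, and the projections to vertices
from~\cite{BBFIPP}. The new ingredient is the averaging operator $\Phi_L$.
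A \emph{star} is a set of edges with a common vertex.

\begin{prop}\label{p:tree}
Let $G$ act on a tree $T$ with edge set $E$, and let $\beta$ be a cocycle on
$E$ of degree $n\geq3$ which vanishes on stars. Then there are cochains $b_L$
on $E$ of degree $n-1$, vanishing on stars, such that
$$
\sup_L\|\delta b_L\|_\infty<\infty\quad\text{and}\quad
\delta b_L\to\beta\ \text{ pointwise as }L\to\infty \ .
$$
\end{prop}
\begin{proof}
We view cochains as functionals on the oriented real chains of the simplicial
complex whose simplices are the finite non-empty sets $\sigma\subset E$. The
\emph{hull} of $\sigma$ is the smallest subtree containing its edges. Every
operator below is equivariant and sends $\sigma$ to a combination of simplices
formed from edges of its hull. In particular, it sends stars to combinations
of stars.

We use acyclic carriers in the following form. To each simplex $\sigma$ of an
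invariant subcomplex assign, equivariantly and monotonically, an acyclic
complex whose number of vertices is bounded in terms of $|\sigma|$. Then this
carrier supports an equivariant augmentation-preserving chain map, and an
equivariant homotopy between any two such maps, all bounded in each degree.
Indeed, in the usual induction one can always take the filling of least
Euclidean norm. This choice is canonical, and it is bounded because in each
degree only finitely many isomorphism types of complexes occur.

For $|\sigma|\geq2$, let $K(\sigma)$ be the subtree obtained from the hull by
deleting the leaves. It is the smallest subtree meeting all edges of $\sigma$.
Call $\sigma$ \emph{aligned} if some segment of $T$, possibly a single vertex,
meets all its edges. For $|\sigma|\geq2$ this means that $K(\sigma)$ is a
segment. For a subtree $Y$, define $r_Y\colon E\to E$ by letting $r_Y(e)$ be
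$e$ if $e$ meets $Y$, and the first edge of the path from $Y$ to $e$
otherwise. This induces a chain map, also denoted $r_Y$.

\smallskip
\emph{Step 1: alignment.} Let $\hat\sigma$ consist of $\sigma$ and of all
edges of the hull which contain a branch vertex of the hull. Then $\hat\sigma$
is monotone in $\sigma$, has the same hull as $\sigma$, and satisfies
$|\hat\sigma|\leq4|\sigma|$.

We claim that if $\hat\rho=\rho$, then the aligned subsets of $\rho$ form a
contractible complex. Suppose $|\rho|\geq2$. Choose $e\in\rho$ containing a
leaf of the hull, and let $e'$ be an edge of $\rho\setminus\{e\}$ nearest to
$e$. Let $w$ be the endpoint of $e'$ nearest to $e$. The path from $e$ to $w$
meets no branch vertex of the hull before $w$, since the edges at such a
vertex belong to $\rho$. So every segment meeting $e$ and another edge of
$\rho$ contains $w$, and therefore meets $e'$. Thus the link of $e$ is a cone
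with apex $e'$, and the complex deformation retracts to the one for
$\rho'=\rho\setminus\{e\}$. As $\hat\rho'=\rho'$, the claim follows by
induction.

Using as carriers the aligned subsets of $\hat\sigma$, and then all subsets of
$\hat\sigma$, we obtain a chain map $A$ with values in aligned chains and a
homotopy $H$, both bounded in each degree, such that
\begin{equation}\label{align}
1-A=\partial H+H\partial \ .
\end{equation}

\emph{Step 2: cutting at scale $L$.} Let $\sigma$ be aligned with
$|\sigma|\geq2$. Identify the vertices of $K(\sigma)$ isometrically with an
interval of integers, and put
$$
\Phi_L\sigma=\frac1L\sum_J r_{J\cap K(\sigma)}\,\sigma \ ,
$$
where $J$ runs over the intervals of $L$ consecutive integers which meet
$K(\sigma)$. This does not depend on the identification. If $\tau$ is a face
of $\sigma$ with $|\tau|\geq2$, then $r_{J\cap K(\sigma)}\tau$ equals
$r_{J\cap K(\tau)}\tau$ when $J$ meets $K(\tau)$. Otherwise it is zero, since
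all edges of $\tau$ then have the same image. Hence
$\partial\Phi_L\sigma=\Phi_L\partial\sigma$ for $|\sigma|\geq3$.

Suppose that two disjoint intervals $J$ and $J'$ both contribute to
$\Phi_L\sigma$. Let $e$ be the edge of $K(\sigma)$ leaving $J$ towards $J'$,
and $e'$ the edge leaving $J'$ towards $J$. Each edge of $T$ is sent to $e$ by
the first projection or to $e'$ by the second. Both projections are injective
on $\sigma$, so $|\sigma|\leq2$. Now the intervals $J$ fall into $L$ families
of pairwise disjoint ones. For $|\sigma|\geq3$ there are therefore at most $L$
non-zero terms, and
\begin{equation}\label{phi}
|\Phi_L\sigma|_1\leq1 \ .
\end{equation}
If $K(\sigma)$ has $m\leq L$ vertices, then $L-m+1$ of these terms are equal
to $\sigma$. So $\Phi_L\sigma\to\sigma$ in norm as $L\to\infty$.

Finally, $\Phi_L$ takes values in the subcomplex $\mathcal K_L$ consisting of
the vertices and of those simplices $\tau$ for which $K(\tau)$ has at most $L$
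vertices.

\smallskip
\emph{Step 3: short simplices.} Put $\Psi\tau=\tau$ for $|\tau|=1$, and
$\Psi\tau=\sum_v r_v\tau$ for $|\tau|\geq2$. The sum is over the vertices of
$T$, and only those of $K(\tau)$ contribute. This is a chain map: in degree
one, $\Psi(e,e')$ is the sum of the pairs of consecutive edges on the path
from $e$ to $e'$. Its values are combinations of stars, so $\beta\Psi=0$.

The hull of $\tau\in\mathcal K_L$ has at most $L+|\tau|$ edges. Taking the
full simplex on these edges as carrier, we get a homotopy $h_L$ on
$\mathcal K_L$, bounded in each degree, with
$1-\Psi=\partial h_L+h_L\partial$. Thus $\beta=\beta h_L\partial$ on the
$n$-chains of $\mathcal K_L$.

Now define
$$
b_L=\beta h_L\Phi_LA+\beta H \ .
$$
This vanishes on stars. It is bounded by~\eqref{phi}, because
$(n-1)$-simplices have at least three vertices. By Steps~2 and~3
and~\eqref{align},
$$
\delta b_L=\beta\Phi_LA+\beta(1-A)=\beta+\beta(\Phi_L-1)A \ .
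$$
The last term is bounded independently of $L$ and tends to zero pointwise.
\end{proof}

\begin{rem}
One cannot conclude that $\beta$ is the coboundary of a bounded cochain. For a
free group acting on its Cayley tree, every class of degree $3$ has a
representative vanishing on stars, and yet the third bounded cohomology is
non-zero by Soma~\cite{soma}.
\end{rem}

Let $N$ be a compact connected oriented $n$-manifold with
$\partial N=Y_1\cup Y_2$, where the $Y_i$ are compact, possibly empty,
submanifolds of codimension zero meeting along their common boundary $Z$. The
components of the preimages of $Y_1$ and of $Y_2$ in $\tilde N$ will be called
\emph{faces}, and those of the preimage of $Z$ \emph{corners}. A singular
cocycle which vanishes on the simplices in $Y_1$ and on those in $Y_2$ defines
an ordinary class in $H^*(N,\partial N)$. In top degree its value on
$[N,\partial N]$ is its value on any relative fundamental cycle $c_0$ with
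$\partial c_0\in C_*(Y_1)+C_*(Y_2)$.

\begin{prop}\label{p:boundary}
Assume $n\geq3$. Let $f\colon\tilde N\to S$ be an equivariant map to a
$\pi_1(N)$-set which is constant on each corner. Let $\beta$ be an $n$-cocycle
on $S$ which vanishes on $f(W)^{n+1}$ for each face $W$. Then
$$
\langle f^*\beta,c\rangle=\langle f^*\beta,[N,\partial N]\rangle
$$
for every locally finite fundamental cycle $c$ of the interior of $N$ with
$|c|_1<\infty$.
\end{prop}
\begin{proof}
Let $Y$ be a component of $\partial N$, with universal covering $\hat Y$. The
graph dual to the decomposition of $\hat Y$ along the preimage of $Z$ is a
tree. For each point of $\hat Y$ not lying over $Z$, attach a new edge to the
vertex representing the piece which contains that point. We obtain a
$\pi_1(Y)$-tree with edge set $E$, and an equivariant surjection
$\hat Y\to E$. By the hypotheses, the composition $\hat Y\to\tilde N\to S$
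factors through $E$, and the pullback of $\beta$ to $E$ vanishes on stars.

Apply Proposition~\ref{p:tree} to each component. This gives bounded singular
cochains $b_L$ on $\partial N$, vanishing on $C_*(Y_1)+C_*(Y_2)$, such that
the $\delta b_L$ are uniformly bounded and converge pointwise to
$f^*\beta|_{\partial N}$.

Let $p\colon N\to N$ be a map homotopic to the identity which collapses a
collar $U$ onto $\partial N$. The prism operator is bounded, so
$\langle f^*\beta,c\rangle=\langle f^*\beta,p_*c\rangle$. Only finitely many
simplices of $c$ are not contained in $U$, and $p$ maps this part of $c$ to a
relative fundamental cycle. Hence, with $c_0$ as above,
$$
p_*c=c_0+\partial u+y \ ,
$$
where $u$ is a finite chain and $y$ is an $\ell^1$-chain in $\partial N$.
Since $\partial y=-\partial c_0$, dominated convergence gives
$$
\langle f^*\beta,y\rangle=\lim_{L\to\infty}\langle\delta b_L,y\rangle
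=-\lim_{L\to\infty}\langle b_L,\partial c_0\rangle=0 \ .
$$
So $\langle f^*\beta,c\rangle=\langle f^*\beta,c_0\rangle$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Let $\pi\colon N\to\bar B$ be the compact bundle with interior $X$. Let $Y_1$
be the union of the boundaries of the fibers, and
$Y_2=\pi^{-1}(\partial\bar B)$. Put $m=\dim B$ and fix $\epsilon>0$.

Let $S_B$ be the set obtained from the universal covering of $\bar B$ by
collapsing each boundary component to a point, and let $f_B$ be the quotient
map. The stabilizers of $S_B$ are amenable. By duality there is a class in
$H^m_b(\bar B,\partial\bar B)$ of norm at most $1$ whose value on the
fundamental class is $\|\bar B,\partial\bar B\|=\|B\|$. Represent its image in
$H^m_b(\bar B)$ by a cocycle $\omega_B$ on $S_B$ with
$\|\omega_B\|_\infty\leq1+\epsilon$. Then $f_B^*\omega_B$ vanishes on the
boundary. It represents the original relative class, because
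$H_b^{m-1}(\partial\bar B)=0$. So its value on $[\bar B,\partial\bar B]$ is
$\|B\|$.

In case (a), construct $S_F$ and $\omega_F$ from $\bar F$ in the same way, and
let $f_F\colon\tilde N\to S_F$ be induced by the projection to $\bar F$.

In case (b) we may assume $\chi(F)<0$, since otherwise $\|F\|=0$. Then
$\pi_1(F)$ has trivial center and so injects into $\pi_1(N)$. Thus $\tilde N$
fibers over the universal covering of $\bar B$, with fiber the universal
covering of $\bar F$. Let $S_F$ be the set of faces over $Y_1$. It is
identified with the set of boundary lines of any one fiber, and so carries a
$\pi_1(N)$-invariant cyclic order. Let $\omega_F=\Or$ be the orientation
cocycle of this order, with values in $\{0,\pm1\}$. Up to a factor $\pm2$ this
is the bounded vertical Euler class used in~\cite{HK}. As $\pi_1(N)$ acts
freely on $\tilde N$, there is an equivariant map $f_F\colon\tilde N\to S_F$
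sending the points of each face over $Y_1$ to that face. An ideal
triangulation of $F$ has $2|\chi(F)|$ triangles, and $\Or$ takes the value $1$
on each of them. Hence $f_F^*\omega_F$ has value $2|\chi(F)|=\|F\|$ on
$[\bar F,\partial\bar F]$.

In both cases we have a cocycle $f_F^*\omega_F$ on $(N,Y_1)$, of norm at most
$1+\epsilon$, whose integral along the fiber is $\|F\|$. Define
$$
f=(f_F,f_B\circ\tilde\pi)\colon\tilde N\to S_F\times S_B \ ,\qquad
\beta=\Alt(\omega_F\times\omega_B) \ ,
$$
where $\Alt$ denotes alternation. On a face one coordinate of $f$ is constant,
so $\omega_F\times\omega_B$ and $\beta$ vanish there. On a corner both
coordinates are constant. Thus Proposition~\ref{p:boundary} applies.

Alternation is homotopic to the identity by a homotopy which uses only the
entries of the given tuple. Therefore $f^*\beta$ represents the relative cup
product of $f_F^*\omega_F$ and $\pi^*f_B^*\omega_B$ in $H^*(N,\partial N)$.
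Integrating along the fiber, we find for every locally finite fundamental
cycle $c$ of finite norm that
\begin{equation}\label{eval}
\|F\|\cdot\|B\|=|\langle f^*\beta,[N,\partial N]\rangle|
=|\langle f^*\beta,c\rangle|\leq\|\beta\|_\infty\cdot|c|_1 \ .
\end{equation}
As $\|\beta\|_\infty\leq(1+\epsilon)^2$, this proves~\eqref{lower}.
\end{proof}

\begin{cor}\label{c:surfaces}
If in case {\rm(b)} both $F$ and $B$ are open surfaces of negative Euler
characteristic, then
$$
\|X\|\geq6\chi(X)>0 \ ,
$$
with equality for $X=F\times B$.
\end{cor}
\begin{proof}
For $\omega_B$ we can now also take the orientation cocycle on the set of
boundary lines. Bucher~\cite{B08} showed that $\Alt(\Or\times\Or)$ is bounded
by $\frac23$ on $S^1\times S^1$, and hence on any product of two cyclically
ordered sets. Since $\|F\|\cdot\|B\|=4\chi(X)$, the inequality follows
from~\eqref{eval}.

For the upper bound, give $F$ and $B$ complete hyperbolic metrics of finite
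area. Then $\|F\times B\|$ is at most the Lipschitz simplicial volume, in
which only uniformly Lipschitz cycles are allowed. By~\cite{LoS}, the ratio of
the Lipschitz simplicial volume to the volume is the same for all complete
non-positively curved manifolds of finite volume with a given universal
covering. For closed products of hyperbolic surfaces this invariant is
$6\chi$ by~\cite{B08}. By Gauss--Bonnet it is $6\chi$ for $F\times B$ too.
\end{proof}

\begin{ex}
The moduli space $\mathcal M_{0,5}$ fibers over the thrice-punctured sphere,
with fiber a sphere with four punctures. So $\|\mathcal M_{0,5}\|\geq12$. The
orbifold $\mathcal M_{1,2}$ is finitely covered by a bundle of punctured tori
over a modular curve, and has Euler characteristic $\frac1{12}$. So its
orbifold simplicial volume is at least $\frac12$. These are the two cases not
covered in~\cite{Ji}.
\end{ex}

\begin{ex}
For a punctured torus $S$, the manifolds $S\times S$ and $S$ have simplicial
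volumes $6$ and $2$, while that of their product is zero. Thus~\eqref{lower}
fails for tame open manifolds in general, and the assumption on the ends in
Theorem~\ref{t:main}(a) cannot be dropped.
\end{ex}

We now turn to locally symmetric spaces. Let $\mathbf G$ be a connected
semisimple adjoint $\Q$-group, none of whose $\Q$-simple factors has compact
group of real points. Let $\X$ be its symmetric space, and
$\Gamma\subset\mathbf G(\Q)\cap\mathbf G(\R)^0$ a torsion-free arithmetic
subgroup.

\begin{thm}\label{t:sym}
Suppose that $\mathbf G$ has $\Q$-rank one, or that it has $\Q$-rank two and
its minimal parabolic $\Q$-subgroups meet $\Gamma$ in amenable groups. Then
$M=\Gamma\backslash\X$ satisfies
$$
C\cdot\vol(M)\leq\|M\|<\infty \ ,
$$
where $C>0$ depends only on $\X$.
\end{thm}
\begin{proof}
The case of surfaces is classical, so assume $n=\dim\X\geq3$. Write
$\X=\prod\X_j$ with irreducible factors, and let $G_j$ be the identity
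component of the isometry group of $\X_j$. Bounded cohomology of these groups
and of their subgroups refers to the discrete topology.

\smallskip
\emph{Step 1: the cocycle.} We claim that the volume class of $\X_j$ has a
bounded, continuous, $G_j$-invariant representative $\beta_j$, a function on
tuples of points of $\X_j$, whose bounded class vanishes on every maximal
proper parabolic subgroup $P\subset G_j$. The unipotent radical of $P$ is
amenable, so restriction from $P$ to a Levi factor $P'$ is an isomorphism in
bounded cohomology. It is therefore enough to prove vanishing on $P'$.

Suppose first that $G_j\neq SL_3(\R)$. Then $\X_j$ has a smooth straightening
of simplices which depends continuously on the vertices, is equivariant under
all isometries, and has top-dimensional simplices of uniformly bounded volume.
In rank one this is geodesic coning~\cite{gromov}. In higher rank it is the
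barycentric straightening of Lafont and Schmidt~\cite{LaS}. Let $\beta_j$ be
the signed volume of straight simplices.

The group $P'$ preserves the grading $\bigoplus\mathfrak g_k$ of the Lie
algebra of $G_j$ defined by the simple restricted root omitted from $P'$.
Multiplication by $(-1)^k$ on $\mathfrak g_k$ is a non-trivial involutive
automorphism commuting with $P'$. Its fixed set in $\X_j$ is a non-empty,
proper, totally geodesic submanifold invariant under $P'$. By equivariance,
straight simplices with vertices in this submanifold are contained in it. So
$\beta_j$ vanishes on an orbit of $P'$.

For $G_j=SL_3(\R)$, the volume class has a bounded continuous representative
by Bucher~\cite{B07}. The involution $\theta(g)={}^tg^{-1}$ reverses the
orientation of the $5$-dimensional space $\X_j$, so by averaging we can
arrange $\theta^*\beta_j=-\beta_j$. On the standard block $SL_2(\R)$, the map
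$\theta$ is an inner automorphism. Hence the class of $\beta_j$ vanishes on
this block. Up to conjugacy the block is a normal subgroup of $P'$ with
abelian quotient, so restriction from $P'$ to it is injective. This proves the
claim.

Let $\beta$ be the cross product of the $\beta_j$. It represents the volume
class of $\X$, and defines a bounded singular cocycle on $M$. A proper
parabolic $\Q$-subgroup $\mathbf P$ projects into a proper parabolic subgroup
of some $G_j$. Therefore $[\beta]\in H^n_b(\Gamma)$ vanishes on
$\Gamma\cap\mathbf P$.

\smallskip
\emph{Step 2: independence of the cycle.} Let $N$ be the Borel--Serre
compactification of $M$, see~\cite{BS}. The boundary of $\tilde N$ is the
union of closed contractible faces, one for each maximal parabolic
$\Q$-subgroup $\mathbf P$, with stabilizer $\Gamma\cap\mathbf P$. In $\Q$-rank
one the faces are disjoint, and we take $Y_1=\partial N$. In $\Q$-rank two
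they are of two types, which give $Y_1$ and $Y_2$. Faces of the same type are
disjoint. Two faces of different types are disjoint or meet in a single
corner, whose stabilizer is the intersection of $\Gamma$ with a minimal
parabolic $\Q$-subgroup.

Let $f\colon\tilde N\to S$ collapse each corner to a point. By hypothesis the
stabilizers of $S$ are amenable, so $[\beta]$ is represented by a cocycle
$\beta'$ on $S$. For each face $W$, Step~1 shows that the restriction of
$\beta'$ to $f(W)$ is $\delta a_W$, for a cochain $a_W$ invariant under the
stabilizer of $W$. There are finitely many orbits of faces, so we can choose
the $a_W$ equivariantly and uniformly bounded. Two different sets $f(W)$ share
at most one point. Thus the $a_W$, extended by zero, define a single cochain
$a$ on $S$. Proposition~\ref{p:boundary} applies to $\beta'-\delta a$. It
shows that $\langle\beta,c\rangle$ has the same value for all locally finite
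fundamental cycles $c$ of $M$ of finite norm.

\smallskip
\emph{Step 3: the value.} As $\X$ has compact quotients, the proportionality
principle of~\cite{LoS} provides a uniformly Lipschitz, locally finite
fundamental cycle $c$ of finite norm. In particular $\|M\|<\infty$. Let $v$ be
the cocycle given by the signed volume of geodesic simplices. It is also shown
in~\cite{LoS} that $\langle v,c\rangle=\vol(M)$ for every such cycle.

Both $\beta$ and $v$ represent the volume class in continuous cohomology, so
$\beta-v=\delta a'$ with $a'$ continuous and invariant under $\prod G_j$. Such
a function is bounded on tuples of bounded diameter, and the simplices of $c$
have bounded diameter. Hence $\langle\delta a',c\rangle=0$ and
$\langle\beta,c\rangle=\vol(M)$. By Step~2 this holds for every locally finite
fundamental cycle of finite norm, and we can take $C=1/\|\beta\|_\infty$.
\end{proof}

The amenability hypothesis holds whenever $\mathbf G$ is quasi-split, since
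then the minimal parabolic $\Q$-subgroups are solvable. This covers the
torsion-free subgroups of finite index in $SL_3(\mathcal O_K)$ and
$Sp_4(\mathcal O_K)$, for every number field $K$. It also gives:

\begin{cor}
Every complete oriented locally symmetric manifold of non-compact type, finite
volume and rank two has positive, finite simplicial volume.
\end{cor}
\begin{proof}
Finiteness follows as in Step~3 above. For positivity we may pass to finite
coverings, and by~\cite{LaS,B07} we may assume that the manifold is not
compact. If it is reducible, it is finitely covered by a product of two
finite-volume manifolds of rank one. These have amenable ends and positive
simplicial volume~\cite{gromov}, so Theorem~\ref{t:main}(a) applies.

If it is irreducible, it is arithmetic by Margulis's theorem, of $\Q$-rank one
or two. In the second case the $\Q$-rank equals the real rank. The minimal
parabolic $\Q$-subgroups are then minimal over $\R$, so their discrete
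subgroups are amenable. Thus Theorem~\ref{t:sym} applies in both cases.
\end{proof}

\begin{rem}
Two questions are not answered here. In higher real rank there are lattices of
$\Q$-rank two which do not satisfy the hypothesis of Theorem~\ref{t:sym}, such
as those in $SL_3$ over an indefinite rational quaternion division algebra.
Also, our bounds concern locally finite cycles. Since the cochains $b_L$ are
not uniformly bounded, they do not show that the relative simplicial volume of
a product of two compact surfaces with boundary is positive.
\end{rem}

\bibliographystyle{amsplain}

\begin{thebibliography}{99}

\bibitem{BS}
A.~Borel and J.-P.~Serre, {\em Corners and arithmetic groups},
Comment.~Math.~Helv. {\bf 48} (1973), 436--491.

\bibitem{B07}
M.~Bucher-Karlsson, {\em Simplicial volume of locally symmetric spaces covered
by $SL_3\R/SO(3)$}, Geom.~Dedicata {\bf 125} (2007), 203--224.

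\bibitem{B08}
M.~Bucher-Karlsson, {\em The simplicial volume of closed manifolds covered by
$\mathbb H^2\times\mathbb H^2$}, J.~Topol. {\bf 1} (2008), 584--602.

\bibitem{BBFIPP}
M.~Bucher, M.~Burger, R.~Frigerio, A.~Iozzi, C.~Pagliantini and
M.~B.~Pozzetti, {\em Isometric embeddings in bounded cohomology},
J.~Topol.~Anal. {\bf 6} (2014), 1--25.

\bibitem{BKK}
M.~Bucher, I.~Kim and S.~Kim, {\em Proportionality principle for the
simplicial volume of families of $\Q$-rank $1$ locally symmetric spaces},
Math.~Z. {\bf 276} (2014), 153--172.

\bibitem{BM}
M.~Bucher and N.~Monod, {\em The bounded cohomology of $SL_2$ over local
fields and $S$-arithmetic groups}, Int.~Math.~Res.~Not. (2019), 1601--1611.

\bibitem{frigerio}
R.~Frigerio, {\sl Bounded cohomology of discrete groups}, Math.~Surveys and
Monographs Vol.~227, American Mathematical Society 2017.

\bibitem{FM}
R.~Frigerio and M.~Moraschini, {\em Gromov's theory of multicomplexes with
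applications to bounded cohomology and simplicial volume},
Mem.~Amer.~Math.~Soc. {\bf 283} (2023).

\bibitem{gromov}
M.~Gromov, {\em Volume and bounded cohomology},
Publ.~Math.~I.H.E.S. {\bf 56} (1982), 5--99.

\bibitem{HK}
M.~Hoster and D.~Kotschick, {\em On the simplicial volumes of fiber bundles},
Proc.~Amer.~Math.~Soc. {\bf 129} (2001), 1229--1232.

\bibitem{Ji}
L.~Ji, {\em Simplicial volume of moduli spaces of Riemann surfaces},
J.~Differential Geom. {\bf 90} (2012), 413--437.

\bibitem{KK}
S.~Kim and I.~Kim, {\em Simplicial volume of $\Q$-rank one locally symmetric
spaces covered by the product of $\R$-rank one symmetric spaces},
Algebr.~Geom.~Topol. {\bf 12} (2012), 1165--1181.

\bibitem{KiKu}
S.~Kim and T.~Kuessner, {\em Simplicial volume of compact manifolds with
amenable boundary}, J.~Topol.~Anal. {\bf 7} (2015), 23--46.

\bibitem{LaS}
J.-F.~Lafont and B.~Schmidt, {\em Simplicial volume of closed locally
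symmetric spaces of non-compact type}, Acta Math. {\bf 197} (2006), 129--143.

\bibitem{LoS}
C.~L\"oh and R.~Sauer, {\em Degree theorems and Lipschitz simplicial volume
for nonpositively curved manifolds of finite volume},
J.~Topol. {\bf 2} (2009), 193--225.

\bibitem{hilbert}
C.~L\"oh and R.~Sauer, {\em Simplicial volume of Hilbert modular varieties},
Comment.~Math.~Helv. {\bf 84} (2009), 457--470.

\bibitem{soma}
T.~Soma, {\em Bounded cohomology and topologically tame Kleinian groups},
Duke Math.~J. {\bf 88} (1997), 357--370.

\end{thebibliography}

\end{document}
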